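\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\T}{\mathbb T^3}
\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\area}{\mathcal H^2}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}

\title[Two-phase flow with surface tension]{Finite energy weak solutions of 3d two-phase Navier--Stokes equations with surface tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
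For two immiscible viscous fluids with surface tension on the 3d torus, we construct global weak solutions with prescribed energy from arbitrary smooth data. The capillary force comes from the interface alone, without an auxiliary varifold. For a dense set of data, weak solutions satisfying the energy inequality exist and are not unique.
\end{abstract}

\maketitle

\noindent{\sl Keywords: two-phase flow, surface tension, weak solution, prescribed energy, convex integration}

\smallskip
\noindent{\sl AMS Subject Classification (2020):} 35Q30, 35R35, 76D45, 35A02

\section{Introduction}

Drops, jets and emulsions consist of two immiscible fluids separated by an interface. The interface moves with the flow and acts back on it through surface tension. We study the standard model of this situation on $\T=\R^3/\mathbb Z^3$:
\begin{equation}\label{eq:main}
\begin{cases}
\partial_tu+\dv(u\otimes u)+\nabla p-\dv\big(2\nu(\chi)Du\big)=\dv\big((I-n\otimes n)|\nabla\chi|\big),\\
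\dv u=0,\\
\partial_t\chi+u\cdot\nabla\chi=0.
\end{cases}
\end{equation}
Here $u$ is the velocity, $Du$ its symmetric gradient, $p$ the pressure, $\chi\in\{0,1\}$ the indicator of one fluid, and $n$ the unit normal of the interface. The viscosities $\nu(0)=\nu_0$ and $\nu(1)=\nu_1$ are arbitrary positive numbers. Both densities and the surface tension coefficient equal $1$.

Write $P(\chi)=|\nabla\chi|(\T)$ for the total variation. For a rectifiable surface $S$ put
\[
\langle\cC_S,\varphi\rangle=\int_S(I-n\otimes n):D\varphi\,d\area ,
\]
and let $\cC_\chi=\cC_S$ when $S$ is the reduced boundary of $\{\chi=1\}$. Let $0<T\le\infty$. A \emph{weak solution} on $[0,T)$ with datum $(u_0,\chi_0)$ is a pair with
\[
u\in L^\infty(0,T;L^2),\quad \nabla u\in L^2(0,T;L^2),\quad \dv u=0,\quad \chi\in L^\infty(0,T;BV(\T;\{0,1\})),
\]
such that
\begin{align}
\int_0^T\!\Big(\int_{\T}u\cdot\partial_t\varphi+\big(u\otimes u-2\nu(\chi)Du\big):D\varphi\,dx-\langle\cC_\chi,\varphi\rangle\Big)dt&=-\int_{\T}u_0\cdot\varphi(0)\,dx,\label{eq:w1}\\
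\int_0^T\!\int_{\T}\chi\,(\partial_t\phi+u\cdot\nabla\phi)\,dx\,dt&=-\int_{\T}\chi_0\,\phi(0)\,dx\label{eq:w2}
\end{align}
for all $\varphi,\phi\in C_c^\infty([0,T)\times\T)$ with $\dv\varphi=0$. The energy, including the part already dissipated, is
\[
\cE(t)=\frac12\|u(t)\|_{L^2}^2+P(\chi(t))+\int_0^t\!\int_{\T}2\nu(\chi)\,Du:Du\,dx\,ds,\qquad E_0=\cE(0).
\]
The \emph{energy inequality} says that $\cE(t)\le\cE(s)$ for all $0\le s\le t<T$. A datum is \emph{smooth} if $u_0$ is smooth and divergence free and $\chi_0$ is the indicator of an open set with smooth nonempty boundary. It is an \emph{equilibrium} if moreover $u_0=0$ and $\cC_{\chi_0}$ vanishes on divergence free fields, as for a ball or a flat layer.

Classical solutions exist for a short time, and globally near stable equilibria; see \cite{DeS,PS}. For large data the difficulty is that $\cC_\chi$ is not weakly continuous: area can be lost in a limit through oscillation or through the collapse of thin layers. Plotnikov \cite{Pl} and Abels \cite{Ab} therefore constructed solutions in which $\cC_\chi$ is replaced by the first variation of a varifold that may be larger than the interface. Abels \cite{Ab} states the existence of weak solutions, in the sense of \eqref{eq:w1}--\eqref{eq:w2}, as an open problem. Abels and R\"oger \cite{AR} obtained weak solutions for a modified model, in which the interface also moves by a Mullins--Sekerka law. Fischer and Hensel \cite{FH} proved weak--strong uniqueness for varifold solutions with an energy inequality. We know of no global existence result for weak solutions of \eqref{eq:main} itself with large data.

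Convex integration was brought to fluid dynamics by De Lellis and Sz\'ekelyhidi \cite{DS1,DS2}. Wiedemann \cite{Wi} used it to obtain global weak solutions of the Euler equations for all finite energy data, at the price of an initial increase of the energy. Buckmaster and Vicol \cite{BV} reached the Navier--Stokes equations by means of intermittent building blocks; their solutions are not known to have finite dissipation. Burczak, Modena and Sz\'ekelyhidi \cite{BMS} worked inside the energy class for strongly shear-thinning fluids.

Our starting point is the scheme of Luo, Tao and Zhang \cite{LTZ} for the Boussinesq system. They relax only the momentum equation, add an intermittent velocity at each step, and then recompute the transported scalar exactly. The scalar thus keeps its classical properties throughout the iteration, while the energy is steered to a prescribed profile. An exactly solved temperature also appears in \cite{CFK}. In \cite{EPP,GS} the magnetic field of ideal MHD is kept exact by composing the flow with volume preserving diffeomorphisms, and we use this device too.

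For \eqref{eq:main}, solving the scalar equation exactly keeps $\chi$ the indicator of a smooth set. In \cite{LTZ} the response of the scalar is a small error. Here it is the main term: the velocity perturbation is negligible even in $H^1$, and the Reynolds stress is cancelled by the new interface that it creates. This gives the following results.

\begin{theorem}\label{t:exist}
Let $(u_0,\chi_0)$ be a smooth datum. There is a bounded continuous function $\underline e$ on $[0,\infty)$, with $\underline e(0)=E_0$, that has the following property. For every bounded continuous $e\ge\underline e$, system \eqref{eq:main} has a weak solution on $[0,\infty)$ with this datum such that
\[
u\in C([0,\infty);H^1),\qquad \chi\in C([0,\infty);L^1),\qquad \cE(t)=e(t)\quad\text{for all }t>0 .
\]
If $\nu_0=\nu_1$, one can take $\underline e\le CE_0$ with an absolute constant $C$.
\end{theorem}

\begin{theorem}\label{t:nonunique}
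Let $(u_0,\chi_0)$ be a smooth datum and $\eps>0$. There is a datum $(\tilde u_0,\tilde\chi_0)\in H^1\times BV$ with
\[
\|\tilde u_0-u_0\|_{H^1}+\|\tilde\chi_0-\chi_0\|_{L^1}\le\eps
\]
that has uncountably many weak solutions on $[0,\infty)$ satisfying the energy inequality. One of them satisfies it with equality.

One can require in addition that $|P(\tilde\chi_0)-P(\chi_0)|\le\eps$, if $[0,\infty)$ is replaced by $[0,T)$ for some $T=T(u_0,\chi_0,\eps)>0$. If $(u_0,\chi_0)$ is an equilibrium, this holds with $T=\infty$.
\end{theorem}

\begin{remark}
Theorem \ref{t:exist} answers the existence question of \cite{Ab} for smooth periodic data in three dimensions. A constant $e$ gives the energy equality between any two positive times. A profile with $e(0)=E_0$ gives $P(\chi(t))\to P(\chi_0)$ as $t\to0$. However, as in \cite{Wi}, the energy of these solutions first rises above $E_0$. We do not prove that every datum has a weak solution with the energy inequality from $t=0$. Two dimensions and unequal densities are not treated either.
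\end{remark}

\begin{remark}
The velocities in Theorem \ref{t:nonunique} are continuous in $H^1$, which is a uniqueness class for a single fluid. The non-uniqueness is therefore due to the interface. It is unrelated to the constructions of non-unique Leray--Hopf solutions for one fluid, such as \cite{HQSZ}.
\end{remark}

The mechanism is as follows. A thin cylinder of one fluid inside the other, of radius $r$, acts modulo pressure as a string with tension $\pi r$. Every Reynolds stress can be cancelled approximately by finitely many strings. We realize each string by a bundle of very many, very thin fingers, drawn out of the existing interface. A curve has zero capacity in three dimensions, and this allows the bundle to be drawn with arbitrarily little dissipation. The bundles take the place of the Mikado flows of \cite{DaS}.

Section 2 states the iterative proposition and deduces both theorems. Section 3 collects the tools, and Section 4 constructs the bundles. Sections 5, 6 and 7 treat the new velocity, the new interface and the new residual. Section 8 finishes the proof of the proposition.

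\section{Main proposition and proof of the main theorems}

The norm $\|D\varphi\|_\infty$ is taken with the operator norm on matrices. Korn's inequality in $L^6$ and Morrey's inequality give
\begin{equation}\label{eq:korn}
\Big\|\varphi-\int_{\T}\varphi\,dx\Big\|_{C^{1/2}}\le C\|D\varphi\|_\infty .
\end{equation}
Let $\cD$ be the set of smooth divergence free fields with zero mean and $\|D\varphi\|_\infty\le1$. For a vector distribution $f$ that annihilates constants, set
\[
\|f\|_*=\sup_{\varphi\in\cD}\langle f,\varphi\rangle .
\]
We shall often use the bound $|\langle\cC_S,\varphi\rangle|\le2\area(S)\|D\varphi\|_\infty$.

\begin{definition}
A \emph{subsolution} on $[0,T)$ is a pair $(u,\chi)\in C([0,T);H^1\times L^1)$ with $\chi(0)\in BV$ and the following properties for $t>0$. The field $u$ is smooth, divergence free and has constant mean. The function $\chi(t)$ is the indicator of an open set with smooth nonempty boundary $\Gamma(t)$, and this set is carried by the flow of $u$. The \emph{residual} $f(t)$ is defined by
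\begin{equation}\label{eq:res}
\langle f,\varphi\rangle=\int_{\T}\partial_tu\cdot\varphi-\big(u\otimes u-2\nu(\chi)Du\big):D\varphi\,dx+\langle\cC_\chi,\varphi\rangle .
\end{equation}
Given a bounded continuous function $e$ on $(0,T)$, the \emph{gap} and the \emph{margin} are
\[
g=e-\cE,\qquad \mu=g-4\|f\|_* .
\]
We call $e$ \emph{admissible} if $\inf_{[t_0,T)}\mu>0$ for every $t_0\in(0,T)$.
\end{definition}

Integration by parts in each phase and on $\Gamma(t)$ shows that $f(t)$ is a vector measure that annihilates constants. Its total variation is locally bounded on $(0,T)$. By \eqref{eq:korn}, $t\mapsto f(t)$ is continuous for $\|\cdot\|_*$.

\begin{proposition}\label{p:main}
Let $(u,\chi)$ be a subsolution and let $e$ be admissible. Let $J\subset(0,T)$ be a compact interval, let $\kappa:(0,T)\to[0,\frac12]$ be continuous with support in the interior of $J$, and let $0<\eta<\frac14$. Then there is a subsolution $(u',\chi')$, equal to $(u,\chi)$ for $t\notin J$, such that on $(0,T)$
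\begin{align}
\|u'-u\|_{H^1}+\|\chi'-\chi\|_{L^1}&\le\eta,\label{eq:p1}\\
P(\chi'-\chi)&\le\kappa g+\eta,\label{eq:p2}\\
|g'-(1-\kappa)g|&\le\eta,\label{eq:p3}\\
\mu'&\ge(1-\kappa-\eta)\mu.\label{eq:p4}
\end{align}
In particular, $e$ is admissible for $(u',\chi')$.
\end{proposition}

The iteration starts from the following lemma, which is proved in Section \ref{s:start}.

\begin{lemma}\label{l:start}
Every smooth datum is the initial value of a subsolution on $[0,\infty)$ for which $h=\cE+4\|f\|_*$ is bounded and $h(t)\to E_0$ as $t\to0$. If $\nu_0=\nu_1$, then $h\le CE_0$ with an absolute constant $C$.
\end{lemma}

We first show that every subsolution is approximated by weak solutions.

\begin{corollary}\label{c:limit}
Let $e$ be admissible for a subsolution $(\bar u,\bar\chi)$, and let $0<\eta<\frac14$. There is a weak solution $(u,\chi)\in C([0,T);H^1\times L^1)$ with the same datum such that
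\[
\|u-\bar u\|_{H^1}+\|\chi-\bar\chi\|_{L^1}\le\eta,\qquad \cE=e\qquad\text{on }(0,T).
\]
\end{corollary}

\begin{proof}
Exhaust $(0,T)$ by compact intervals $J_q$, each contained in the interior of the next. Let $\kappa_q$ equal $\frac12$ on $J_q$ and have support in the interior of $J_{q+1}$. Starting from $(u^0,\chi^0)=(\bar u,\bar\chi)$, apply Proposition \ref{p:main} repeatedly with $\kappa_q$ and $\eta_q=2^{-q-1}\eta$.

By \eqref{eq:p1}, $(u^q,\chi^q)$ converges in $H^1\times L^1$, uniformly on $[0,T)$, to a pair $(u,\chi)$ with the same datum. On $J_{q_0}$ we have $0<g^{q+1}\le\frac12g^q+\eta_q$ for $q\ge q_0$, so $\sum_q\sup_{J_{q_0}}g^q<\infty$. By \eqref{eq:p2}, $\chi^q\to\chi$ in the norm of $BV$, locally uniformly on $(0,T)$. In the same sense $\|f^q\|_*\le g^q/4\to0$. It follows that $\cE(t)=\lim\cE^q(t)=e(t)$ for $t>0$. Since $e$ is bounded, $(u,\chi)$ lies in the class required of a weak solution.

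The map $\xi\mapsto|\xi|I-\xi\otimes\xi/|\xi|$ is Lipschitz and homogeneous of degree one. Hence
\[
|\langle\cC_{\chi^q}-\cC_\chi,\varphi\rangle|\le C\,P(\chi^q-\chi)\|D\varphi\|_\infty .
\]
We can therefore pass to the limit in \eqref{eq:res} and in the transport equation. This proves \eqref{eq:w1} and \eqref{eq:w2} for test functions that vanish near $t=0$. The general case follows by a cutoff in time, because $(u,\chi)$ is continuous at $t=0$ and $P(\chi(t))$ is bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:exist}]
Take the subsolution of Lemma \ref{l:start} and set $\underline e(t)=h(t)+E_0\min(t,1)$. Since $E_0>0$, every bounded continuous $e\ge\underline e$ is admissible. Apply Corollary \ref{c:limit}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:nonunique}]
As in \cite{DS2}, we produce the new datum by iterating on shrinking time intervals. Take the subsolution of Lemma \ref{l:start}, or the stationary one if the datum is an equilibrium. In the latter case $h\equiv E_0$. Fix $T_1\in(0,\infty]$, a constant $e>\sup_{(0,T_1)}h$, and small numbers $s\in(0,T_1)$ and $\eta>0$.

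Apply Proposition \ref{p:main} repeatedly on $[0,T_1)$, with intervals $J_q$ shrinking to $\{s\}$, with $\kappa_q(s)=\frac12$, and with $\eta_q=2^{-q-1}\eta$. The iterates converge uniformly in $H^1\times L^1$. As above, $\sum_qg^q(s)<\infty$. So $\chi^q(s)$ converges in $BV$, and the limit satisfies $\cE(s)=e$.

For each $t_0>s$ the iterates are eventually independent of $q$ on $[t_0,T_1)$. There $\mu^{q+1}\ge(1-\eta_q)\mu^q$ for large $q$. Hence the limit is smooth for $t>s$, and its margin is bounded away from zero on $[t_0,T_1)$.

Now make $s$ the initial time. We obtain a subsolution on $[0,T)$, where $T=T_1-s$. Its datum $(\tilde u_0,\tilde\chi_0)$ has energy $\tilde E_0\le e$, and the constant $\tilde E_0$ is admissible. Let $\mu$ be the corresponding margin and put $\mu_*(t)=\inf_{[t,T)}\mu$. This function is positive, bounded, continuous and nondecreasing on $(0,T)$. For $0\le\theta<1$ the profile
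\[
e_\theta=\tilde E_0-\theta\mu_*
\]
has margin at least $(1-\theta)\mu$, so it is admissible. Corollary \ref{c:limit} gives a weak solution with $\cE=e_\theta$ on $(0,T)$. These solutions are distinct and satisfy the energy inequality, with equality when $\theta=0$.

As $s,\eta\to0$, the datum $(\tilde u_0,\tilde\chi_0)$ tends to $(u_0,\chi_0)$ in $H^1\times L^1$. The choice $T_1=\infty$ proves the first assertion. For the others take $e=E_0+\eps/2$, which is allowed if $T_1$ is small or if the datum is an equilibrium. For small $s$ and $\eta$, the bound $\tilde E_0\le e$ gives $P(\tilde\chi_0)\le P(\chi_0)+\eps$. Lower semicontinuity of the perimeter gives $P(\tilde\chi_0)\ge P(\chi_0)-\eps$.
\end{proof}

\section{Technical tools}

\subsection{A nonnegative Reynolds stress}

\begin{lemma}\label{l:stress}
Let $f$ be a finite vector measure that annihilates constants. Let $m\ge2\|f\|_*$ and $0<\eps<1$. There is a field $Q$ of positive semidefinite symmetric matrices such that $\int\tr Q\,dx=m$, $\Lip Q\le Cm\eps^{-4}$, and
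\[
\Big|\langle f,\varphi\rangle+\int_{\T}Q:D\varphi\,dx\Big|\le C\eps^{1/2}|f|(\T)\qquad\text{for all }\varphi\in\cD .
\]
\end{lemma}

\begin{proof}
By the Hahn--Banach theorem there is a symmetric matrix valued measure $R$ with $\langle f,\varphi\rangle=\int D\varphi:dR$ for divergence free $\varphi$, whose total variation in the trace norm $|\cdot|_1$ is $\|f\|_*$. Let $R_\eps$ be its mollification at scale $\eps$ by an even nonnegative kernel, and let $\lambda_1\ge\lambda_2\ge\lambda_3$ be the eigenvalues of $R_\eps$. Then
\[
\lambda_1I-R_\eps\ge0,\qquad \tr(\lambda_1I-R_\eps)\le2(\lambda_1-\lambda_3)\le2|R_\eps|_1 .
\]
So there is a constant $c\ge0$ for which $Q=(\lambda_1+c)I-R_\eps$ has $\int\tr Q\,dx=m$. The Lipschitz bound follows from that of $R_\eps$. For $\varphi\in\cD$ we have $\langle f,\varphi\rangle+\int Q:D\varphi\,dx=\langle f,\varphi-\varphi_\eps\rangle$, and \eqref{eq:korn} concludes the proof.
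\end{proof}

\subsection{Decomposition into strings}

Representing a force by stressed segments is classical in the theory of Michell trusses; see \cite{BGS}. We need segments under tension that can be reached from the interface along a straight line.

A \emph{segment} $s=(A,k,l)$ has initial point $A\in\T$, unit direction $k$ and length $l>0$. It defines the functional
\[
\langle\Sigma_s,\varphi\rangle=k\cdot\big(\varphi(A+lk)-\varphi(A)\big)=\int_0^lk\cdot D\varphi(A+zk)\,k\,dz .
\]
Let $\Gamma$ be the smooth nonempty boundary of an open set. We say that $s$ is \emph{anchored} to $\Gamma$ if it has a \emph{carrier}, that is, an embedded arc
\[
\gamma=\{A+zk:\ z_-\le z\le z_+\},\qquad z_-<0,\quad z_+>l,
\]
which meets $\Gamma$ at exactly one point $A-ak$, transversally, with $z_-<-a<0$. This property survives small translations of $s$ and $\gamma$ together.

\begin{lemma}\label{l:strings}
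Let $Q$ be a continuous field of positive semidefinite symmetric matrices, let $\mathcal G$ be a finite union of compact smooth curves, and let $\eta>0$. There are finitely many segments $s_j$ anchored to $\Gamma$, and tensions $\vartheta_j>0$, with the following properties. The carriers are disjoint from each other and from $\mathcal G$, and for all smooth $\varphi$
\[
\Big|\sum_j\vartheta_jl_j-\int_{\T}\tr Q\,dx\Big|\le\eta,\qquad
\Big|\sum_j\vartheta_j\langle\Sigma_{s_j},\varphi\rangle-\int_{\T}Q:D\varphi\,dx\Big|\le\eta\|D\varphi\|_\infty .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:korn}, $\Sigma_s$ depends continuously on $(A,k,l)$, up to $l=0$, uniformly over $\|D\varphi\|_\infty\le1$. All approximations below are in this sense.

By the Vitali covering theorem and the spectral theorem, $Q$ is an $L^1$ limit of finite sums of fields $c\,1_B\,k\otimes k$, where $c>0$, $B$ is a small ball and $|k|=1$. By Fubini's theorem, $\int_Bk\cdot D\varphi\,k\,dx$ is the integral of $\langle\Sigma_s,\varphi\rangle$ over the chords $s$ of $B$ parallel to $k$. Likewise $|B|$ is the integral of their lengths. Riemann sums give both inequalities, with room to spare.

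Perturb each direction $k$ so that its coordinates are rationally independent. Then every ray in the direction $-k$ is injective and dense, so it meets $\Gamma$. Apply Sard's theorem to the projection along $k$ of the lift of $\Gamma$ to $\R^3$. It shows that, after a small translation, the whole line $A+\R k$ meets $\Gamma$ only transversally. Cut the segment at its finitely many points on $\Gamma$ and shorten the pieces slightly at both ends. Each piece is now anchored, at the first point of $\Gamma$ behind it.

Finally, the translations for which a carrier meets a given smooth curve form a null set in $\R^3$. Translating the segments slightly, one after another, gives the disjointness.
\end{proof}

\subsection{Small distortions}

We control only the symmetric gradient of a test field. For this reason we pull it back as a one-form.

\begin{lemma}\label{l:dist}
Let $Y$ be a volume preserving diffeomorphism of $\T$ with $\|Y-\mathrm{id}\|_{C^2}\le\beta$, where $\beta$ is smaller than an absolute constant. For $\varphi\in\cD$ set $\tilde\varphi=(\nabla Y)^T(\varphi\circ Y)$. Then $\|D\tilde\varphi\|_\infty\le2$ and $\|\dv\tilde\varphi\|_\infty\le C\beta$. For every smooth surface $S$ and every Lipschitz matrix field $Q$,
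\begin{gather*}
|\area(Y(S))-\area(S)|+|\langle\cC_{Y(S)},\varphi\rangle-\langle\cC_S,\tilde\varphi\rangle|\le C\beta\,\area(S),\\
\Big|\int_{\T}Q:(D\tilde\varphi-D\varphi)\,dx\Big|\le C\beta\big(\|Q\|_{L^1}+\Lip Q\big).
\end{gather*}
\end{lemma}

\begin{proof}
We have
\[
D\tilde\varphi=(\nabla Y)^T(D\varphi\circ Y)\nabla Y+\sum_i(\varphi_i\circ Y)\nabla^2Y_i .
\]
By \eqref{eq:korn}, $\|D\tilde\varphi-D\varphi\circ Y\|_\infty\le C\beta$. This gives the first two bounds. Under $Y$, the normal of $S$ changes by $O(\beta)$ and its area element by a factor $1+O(\beta)$, which gives the third. The last follows from $\int Q:(D\varphi\circ Y)\,dx=\int(Q\circ Y^{-1}):D\varphi\,dx$.
\end{proof}

\subsection{The first subsolution}\label{s:start}

\begin{proof}[Proof of Lemma \ref{l:start}]
Choose a Fourier truncation $v_0$ of $u_0$ for which $v_1=e^{\nu_0t\Delta}(u_0-v_0)$ satisfies $\int_0^\infty\|Dv_1\|_\infty dt\le\frac12$. Let $V_N$ be the space of divergence free trigonometric polynomials of degree at most $N$ in each variable. Let $K$ be convolution with the Fej\'er kernel of order $N$. It is an average of translations, and its symbol lies in $(0,1]$ for the frequencies of $V_N$ and vanishes for all others. Put $\|v\|_K^2=\int K^{-1}v\cdot v\,dx\ge\|v\|_{L^2}^2$. Fix $N$ with $v_0\in V_N$ and $\|v_0\|_K\le2\|u_0\|_{L^2}$.

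Let $v_2$ be a divergence free field with zero mean, to be chosen below. It will be smooth for $t>0$, continuous on $[0,\infty)$ with values in every $C^j$, zero for $t=0$ and for $t\ge1$, and as small as we wish in $C_tC^1_x$. With $\mathbb P$ the Leray projection, solve
\[
\partial_tv-\nu_0\Delta v+K\mathbb P\,\cC_\chi=0,\qquad v(0)=v_0,\qquad v(t)\in V_N,
\]
where $\chi$ is the transport of $\chi_0$ by $u=v+v_1+v_2$. The flow of $u$, in the $C^1$ norm, is a locally Lipschitz function of $v\in C_tV_N$, and hence so is $K\mathbb P\,\cC_\chi$. A contraction argument gives a local solution, which is smooth for $t>0$.

Test the equation with $K^{-1}v$ and use $\frac d{dt}P(\chi)=\langle\cC_\chi,u\rangle$. This gives
\[
\frac d{dt}\Big(\frac12\|v\|_K^2+P(\chi)\Big)+\nu_0\|\nabla v\|_K^2=\langle\cC_\chi,v_1+v_2\rangle\le2\|D(v_1+v_2)\|_\infty P(\chi).
\]
So the solution is global and $\cE\le CE_0$, where $C$ depends only on $\nu_1/\nu_0$. The residual is $f=\partial_tv_2+f^\flat$ on divergence free fields, where
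\[
\langle f^\flat,\varphi\rangle=\langle\cC_\chi,\varphi-K\varphi\rangle+\int_{\T}\big(2\nu(\chi)Du-2\nu_0D(v+v_1)-u\otimes u\big):D\varphi\,dx .
\]
Since $V_N$ is finite dimensional, $\|f^\flat\|_*$ is bounded on $[0,\infty)$. If $\nu_0=\nu_1$, the viscous terms reduce to $2\nu_0Dv_2$, so $\|f^\flat\|_*\le CE_0$. Moreover, $f^\flat$ is continuous at $t=0$ for $\|\cdot\|_*$, and the measure $f^\flat(0)$ does not depend on $v_2$.

By \eqref{eq:korn}, the mollifications of $f^\flat(0)$ converge to it in $\|\cdot\|_*$. Taking Leray projections of successive differences, we write
\[
-f^\flat(0)=\sum_{j\ge1}a_j,\qquad \sum_{j\ge1}\|a_j\|_*\le\|f^\flat(0)\|_*+E_0,
\]
with $a_j$ smooth, divergence free and of zero mean. Fix a smooth $\zeta$ that equals $1$ near $0$ and vanishes on $[1,\infty)$, and set
\[
v_2(t)=\sum_{j\ge1}t\,\zeta(t/s_j)\,a_j .
\]
If $s_j\downarrow0$ are small enough, then $v_2$ has all the properties listed above. We have $\|\partial_tv_2\|_*\le C\sum\|a_j\|_*$. By dominated convergence, $\partial_tv_2\to-f^\flat(0)$ in $\|\cdot\|_*$ as $t\to0$. Thus $\|f(t)\|_*\to0$, and the lemma follows.
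\end{proof}

\section{Intermittent bundles of fingers}

In this section points are written $(y,z)\in\R^2\times\R$, and normals $n=(n_y,n_z)$. The map $(y,z)\mapsto(c_1y,c_2z)$, with $c_1,c_2>0$, sends a surface $S$ to a surface of area at most
\begin{equation}\label{eq:scale}
c_1c_2\int_S|n_y|\,d\area+c_1^2\int_S|n_z|\,d\area .
\end{equation}

\subsection{Elementary flows and a model finger}

For a planar vector field $F(y)$ and a function $\omega(z)$, the field
\[
V[F,\omega]=\big(-\omega'(z)F(y),\ \omega(z)\dv F(y)\big)
\]
is divergence free. We use three of its properties.
\begin{itemize}
\item Where $\omega\equiv1$, it is the vertical shear $(0,\dv F)$.
\item Where $F\equiv y/2$, its flow is $(y,z)\mapsto(Z_\tau'(z)^{-1/2}y,Z_\tau(z))$, with $Z_\tau$ the flow of $\omega$. Here $\omega$ may depend on the time $\tau$.
\item If $\omega(0)=0$, its flow preserves the plane $\{z=0\}$.
\end{itemize}
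Whenever we perform several flows in succession, we reparametrize time by a fixed smooth function, so that the field vanishes near the junctions and the endpoints.

\begin{lemma}\label{l:finger}
Let $a,l,\delta,\eps>0$ and $L=a+l$. There are $r_*>0$ and a smooth divergence free field $\hat v$, compactly supported in $\{0<\tau<1,\ |y|<1\}$, with the following property. Its time one map sends the disc $\{|y|<1,\ z=0\}$ to a surface
\[
\hat S\subset\{-\delta/2\le z\le L+\delta/2\}
\]
that contains the cylinder $\hat W=\{|y|=r_*,\ a\le z\le L\}$, and
\[
\int_{\hat S\setminus\hat W}|n_y|\,d\area\le\eps r_* .
\]
\end{lemma}

\begin{proof}
Fix a radial $\Phi\in C_c^\infty(\R^2)$ with $\int\Phi=0$, $|\Phi|\le1$, $\Phi(0)=1$ and $\{\Phi>0\}=\{|y|<1\}$. We require that its radial derivative be negative for $0<|y|<1$, and that its nonzero level sets have uniformly bounded length. For $0<z<1$ the level set $\{\Phi=z\}$ is a circle, whose radius $r_0(z)$ is smooth in $z$.

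We have $\Phi=\dv F$ for a radial $F\in C_c^\infty$. Take $\omega\in C_c^\infty$ equal to $1$ on $[-1,1]$. The time one map of $V[F,\omega]$ sends $\{z=0\}$ to the graph of $\Phi$.

Let $0<\sigma<\min(\frac14,\frac\delta2)$ and $r_*^2=l^{-1}\int_\sigma^{1-\sigma}r_0^2\,dz$. Then $r_*$ is bounded below as $\sigma\to0$. Choose an increasing diffeomorphism $Z$ of $\R$, equal to the identity outside a compact set, with
\begin{gather*}
Z(-1)=-\sigma,\quad Z(0)=0,\quad Z(\sigma)=a,\quad Z(1-\sigma)=L,\quad Z(1)=L+\delta/2,\\
Z'=(r_0/r_*)^2\quad\text{on }[\sigma,1-\sigma].
\end{gather*}
The isotopy $Z_\tau=(1-\tau)\mathrm{id}+\tau Z$ has a compactly supported velocity $\omega_\tau$ with $\omega_\tau(0)=0$. Apply the flow of $V[\tilde F,\omega_\tau]$, where $\tilde F\in C_c^\infty$ equals $y/2$ on a large disc. If the disc is large enough, the part of the graph above the support of $\Phi$ is moved by the explicit formula. The rest of the graph stays in $\{z=0\}$.

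For $z\ne0$, the slice of the resulting surface at height $Z(z)$ is $Z'(z)^{-1/2}\{\Phi=z\}$. For $\sigma\le z\le1-\sigma$ this is the circle of radius $r_*$, and these circles form $\hat W$. By the coarea formula, the integral of $|n_y|$ over the remainder is at most
\[
C\Big(\int_{-1}^0+\int_0^\sigma+\int_{1-\sigma}^1\Big)Z'(z)^{1/2}dz
\le C\big(\sqrt\sigma+\sqrt{\sigma a}+\sqrt{\sigma\delta}\big).
\]
For small $\sigma$ this is at most $\eps r_*$. Finally, conjugate the whole flow by a dilation in $y$, so that its support lies in $\{|y|<1\}$. This multiplies $r_*$ and the integral of $|n_y|$ by the same factor.
\end{proof}

\subsection{The bundle}

\begin{proposition}\label{p:bundle}
Let $s=(A,k,l)$ be anchored to $\Gamma$ with carrier $\gamma$, and let $\vartheta,\eta>0$. There are an open set $U$ in the $\eta$-neighbourhood of $\gamma$ and a smooth divergence free field $v$ with zero mean, compactly supported in $(0,1)\times U$, such that the following holds. Let $\psi_\tau$ be the flow of $v$ and $S_\tau=\psi_\tau(\Gamma)\cap U$. Then for $0\le\tau\le1$ and all smooth $\varphi$,
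\begin{gather}
|U|+\area(S_0)+\|v(\tau)\|_{H^1}+\|\partial_\tau v(\tau)\|_{L^1}\le\eta,\label{eq:b1}\\
\area(S_\tau)\le2\vartheta l+\eta,\qquad \area(S_1)\ge2\vartheta l,\label{eq:b2}\\
|\langle\cC_{S_1}-\vartheta\Sigma_s,\varphi\rangle|\le\eta\|D\varphi\|_\infty+\vartheta l\|\dv\varphi\|_\infty .\label{eq:b3}
\end{gather}
\end{proposition}

\begin{proof}
Use orthonormal coordinates with the $z$-axis along $k$ and the origin at $\gamma\cap\Gamma$. Then $s=\{0\}\times[a,L]$ with $L=a+l$. Fix $\delta>0$ with $\{0\}\times[-\delta,L+\delta]\subset\gamma$. For small $\rho_0$ the tube
\[
U=\{|y|<\rho_0\}\times(-\delta,L+\delta)
\]
is embedded in $\T$, and $\Gamma\cap U$ is a smooth graph $z=\xi(y)$ with $\xi(0)=0$. A divergence free field with compact support in $U$ has zero mean, because $v_i=\dv(x_iv)$ in $U$.

We perform three flows. Their parameters are chosen in this order: $\rho_0$ small, $\eps$ small, $\Lambda\ge1$ large, and finally $h\to0$. The symbol $o(1)$ refers to the last limit.

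\smallskip
\noindent{\bf Step 1: Flattening.} Fix $\phi_0\in C_c^\infty(\{|y|<1\})$ equal to $1$ for $|y|\le\frac12$. Fix $\omega_0\in C_c^\infty(-\delta,\delta)$ equal to $1$ on $[-\frac\delta2,\frac\delta2]$. Put
\[
F_0(y)=-\phi_0(y/\rho_0)\Big(\int_0^{y_1}\xi(y_1',y_2)\,dy_1',\ 0\Big).
\]
Then $|\nabla^jF_0|\le C\rho_0^{2-j}$ for $j\le2$, and $\|V[F_0,\omega_0]\|_{H^1}\le C\rho_0$. Under the flow of this field, the interface in $U$ is the graph of $\xi+\tau\dv F_0$, whose area is at most $C\rho_0^2$. At $\tau=1$ it coincides with $\{z=0\}$ for $|y|<\rho_0/2$. The next two flows are supported in this thinner tube.

\smallskip
\noindent{\bf Step 2: An array of short fingers.} Take $\hat v$ and $r_*$ from Lemma \ref{l:finger}, and put $b=\vartheta/(\pi r_*)$. Let $N$ run through the perfect squares and set
\[
h=(\Lambda^2N)^{-1/3},\qquad \lambda=b\Lambda^2h^{5/2},\qquad \rho=2b\Lambda h .
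\]
Then
\begin{equation}\label{eq:par}
N\lambda h^{1/2}=b,\qquad Nh^3=\Lambda^{-2},\qquad N^{1/2}\lambda=\rho/2 .
\end{equation}
By the last relation, the disc $\{|y|<\rho\}$ contains $N$ disjoint discs $\{|y-y_i|<\lambda\}$. Above each of them use the divergence free field
\[
v=(\lambda\hat v_y,\ h\hat v_z)\Big(\tau,\frac{y-y_i}\lambda,\frac zh\Big).
\]
For small $h$ it is supported in $U$, and $\lambda\le h$. Thus $|\nabla v|\le Ch/\lambda$ on a set of volume at most $CN\lambda^2h$, and
\[
\|\nabla v\|_{L^2}^2\le CNh^3=C\Lambda^{-2},\qquad \|v\|_{L^2}+\|\partial_\tau v\|_{L^1}=o(1).
\]
Here $C$ depends on $\hat v$ but not on $\Lambda$. By \eqref{eq:scale}, the interface above the $N$ discs has area at most $CN(\lambda h+\lambda^2)=o(1)$ during this step. At the end it consists of $N$ translates of the image of $\hat S$ under $(y,z)\mapsto(\lambda y,hz)$. We call them the fingers.

\smallskip
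\noindent{\bf Step 3: Stretching.} Fix $\omega\in C_c^\infty(-\delta,L+\delta)$ with $\omega(z)=z$ on $[-\frac\delta2,L+\frac\delta2]$. Fix a smooth $\phi$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Set
\begin{gather*}
\ell=h+(1-h)\tau,\qquad \omega_\tau(z)=(1-h)\,\omega(z/\ell),\\
F(y)=\frac y2\,\phi\Big(\frac1\Lambda\log\frac{|y|}\rho\Big),\qquad v=V[F,\omega_\tau].
\end{gather*}
The field $F$ is supported in $|y|\le\rho':=e^\Lambda\rho$, and $\rho'<\rho_0/2$ for small $h$. We have $|F|\le C\rho'$ and $|\nabla F|\le C$. The Hessian of $F$ is supported in $\rho\le|y|\le\rho'$ and is bounded there by $C/(\Lambda|y|)$. Hence $\|\nabla^2F\|_{L^2(\R^2)}^2\le C/\Lambda$. The support of $\omega_\tau$ has length at most $C\ell$. Since $h\le\ell\le1$ and $\rho'/h$ does not depend on $h$, we get
\begin{align*}
\|v\|_{H^1}^2&\le C\Big(\frac\ell\Lambda+\frac{\rho'^2}\ell+\frac{\rho'^4}{\ell^3}\Big)\le\frac C\Lambda+o(1),\\
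\|\partial_\tau v\|_{L^1}&\le C\Big(\rho'^2+\frac{\rho'^3}\ell\Big)=o(1).
\end{align*}
Together with Steps 1 and 2, this proves \eqref{eq:b1}.

The fingers start in $\{|y|\le\rho,\ -\frac\delta2\le z/h\le L+\frac\delta2\}$. They move by
\[
(y,z)\mapsto\big((h/\ell)^{1/2}y,\ (\ell/h)z\big),
\]
because this motion keeps them in the region where $v$ is linear. The rest of the interface in $\{|y|<\rho_0/2\}$ stays in the plane $\{z=0\}$. So at time $\tau$ each finger is a translate of the image of $\hat S$ under $(y,z)\mapsto(\lambda(h/\ell)^{1/2}y,\ell z)$. By \eqref{eq:scale} and \eqref{eq:par}, their total area is at most
\[
b\,\ell^{1/2}\int_{\hat S}|n_y|\,d\area+CN\lambda^2\le2\vartheta l+\eps\vartheta+o(1).
\]
At $\tau=1$ the images of $\hat W$ are $N$ disjoint cylinders $\partial B_i\times[a,L]$. The discs $B_i\subset\{|y|\le\rho\}$ have radius $r=\lambda h^{1/2}r_*$, so that
\[
\pi Nr=\vartheta .
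\]
These cylinders have total area $2\vartheta l$. The remainder of $S_1$ has area at most $\eps\vartheta+C\rho_0^2+o(1)$. This proves \eqref{eq:b2}.

\smallskip
\noindent{\bf Step 4: The capillary force.} Let $\mathbf t$ be the unit tangent of $\partial B_i$. On the $i$-th cylinder,
\[
(I-n\otimes n):D\varphi=\partial_z\varphi_z+\mathbf t\cdot\partial_{\mathbf t}\varphi .
\]
At each height, integration by parts on the circle and the divergence theorem give
\[
\int_{\partial B_i}\mathbf t\cdot\partial_{\mathbf t}\varphi=\frac1r\int_{\partial B_i}n\cdot\varphi=\frac1r\int_{B_i}(\dv\varphi-\partial_z\varphi_z).
\]
Write $j(y)=\varphi_z(y,L)-\varphi_z(y,a)$. The contribution of the cylinder to $\langle\cC_{S_1},\varphi\rangle$ is then
\[
\int_{\partial B_i}j-\frac1r\int_{B_i}j+\frac1r\int_{B_i\times[a,L]}\dv\varphi .
\]
We have $j(0)=\langle\Sigma_s,\varphi\rangle$. By \eqref{eq:korn}, $|j(y)-j(0)|\le C\rho^{1/2}\|D\varphi\|_\infty$ for $|y|\le\rho$. So the first two terms equal $\pi r\langle\Sigma_s,\varphi\rangle$, up to an error of at most $Cr\rho^{1/2}\|D\varphi\|_\infty$. The third is at most $\pi rl\|\dv\varphi\|_\infty$ in absolute value. Sum over $i$ and use $\pi Nr=\vartheta$. The remainder of $S_1$ contributes at most twice its area times $\|D\varphi\|_\infty$. This proves \eqref{eq:b3}.
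\end{proof}

\section{The new velocity: construction and estimates}

From now on $(u,\chi)$, $e$, $J$ and $\kappa$ are as in Proposition \ref{p:main}. We extend $\kappa f$ and $\kappa g$ by zero to all times. Let $X(t)$ be the flow of $u$, with $X(\min J)=\mathrm{id}$.

\subsection{Parameters}

Fix a small $\eps>0$ and an integer $M\ge1/\eps$. Choose a time step $0<\beta\le\eps^5$ so small that two conditions hold. First, the $\beta$-neighbourhood of the support of $\kappa$ lies in the interior of $J$. Second,
\begin{equation}\label{eq:osc}
\|(\kappa f)(t)-(\kappa f)(t')\|_*+|(\kappa g)(t)-(\kappa g)(t')|\le\eps\qquad\text{if }|t-t'|\le\beta .
\end{equation}
A last parameter $\eta_1>0$ is chosen after everything else.

Constants denoted by $C$ or hidden in $O(\cdot)$ depend only on the objects in Proposition \ref{p:main} and on the viscosities. Constants denoted by $C_1$ may also depend on all choices made before $\eta_1$, but not on $\eta_1$.

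\subsection{Choice of the strings}

Let $t_i=i\beta$. If $\kappa(t_i)>0$, apply Lemma \ref{l:stress} to $(\kappa f)(t_i)$ with $m=\frac12(\kappa g)(t_i)$. This is allowed because $g>4\|f\|_*$. We obtain $Q_i\ge0$ with
\begin{equation}\label{eq:Q}
\begin{gathered}
2\int_{\T}\tr Q_i\,dx=(\kappa g)(t_i),\qquad \Lip Q_i\le C\eps^{-4},\\
\Big|\langle(\kappa f)(t_i),\varphi\rangle+\int_{\T}Q_i:D\varphi\,dx\Big|\le C\eps^{1/2}\qquad(\varphi\in\cD).
\end{gathered}
\end{equation}
For each such $i$ and each $p=1,\dots,M$, apply Lemma \ref{l:strings} to $Q_i/M$ and $\Gamma(t_i)$, with accuracy $\eps/M$. This gives a \emph{group} $G_{i,p}$ of indices $\alpha$, each with a segment $s_\alpha$ of length $l_\alpha$, a tension $\vartheta_\alpha$ and a carrier $\gamma_\alpha$. For the other values of $i$, let $Q_i=0$ and let the groups be empty.

We choose the groups one after another, using the set $\mathcal G$ in Lemma \ref{l:strings} to avoid all earlier carriers, transported to the time $t_i$. In this way the curves $X(t_i)^{-1}(\gamma_\alpha)$ are pairwise disjoint. Here and below, $i$ is the first index of the group containing $\alpha$.

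\subsection{Switching in time}

A bundle is not in equilibrium while it is being drawn out or retracted. We therefore move only two groups at a time.

Divide $[t_i,t_{i+1}]$ into $M$ equal consecutive intervals $I_{i,1},\dots,I_{i,M}$. For $\alpha\in G_{i,p}$ fix a smooth function $\tau_\alpha:\R\to[0,1]$. It rises from $0$ to $1$ on $I_{i-1,p}$, then equals $1$, falls back to $0$ on $I_{i,p}$, and vanishes at all other times. At a time $t\in I_{i,p}$ there are three kinds of groups.
\begin{itemize}
\item The $M-1$ groups $G_{i,p'}$ with $p'>p$ and $G_{i+1,p'}$ with $p'<p$ are \emph{complete}: they have $\tau_\alpha(t)=1$.
\item The two groups $G_{i,p}$ and $G_{i+1,p}$ are \emph{in transit}.
\item All other groups are \emph{absent}: they have $\tau_\alpha(t)=0$.
\end{itemize}

\subsection{The perturbation}

Apply Proposition \ref{p:bundle} to $s_\alpha$, $\vartheta_\alpha$ and $\Gamma(t_i)$, with accuracy $\eta_1$. We obtain $U_\alpha$, $v^\alpha$, $\psi^\alpha_\tau$ and $S^\alpha_\tau$. For small $\eta_1$ the sets $X(t_i)^{-1}(U_\alpha)$ are pairwise disjoint. Put $Y_i(t)=X(t)\circ X(t_i)^{-1}$, so that
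\begin{equation}\label{eq:Y}
\|Y_i(t)-\mathrm{id}\|_{C^2}\le C\beta\qquad\text{for }|t-t_i|\le\beta .
\end{equation}
With the notation $Y_*v=(\nabla Y\,v)\circ Y^{-1}$, define
\[
w(t)=\sum_\alpha\dot\tau_\alpha(t)\,Y_i(t)_*\,v^\alpha(\tau_\alpha(t)),\qquad u'=u+w .
\]
The field $w$ is smooth and vanishes for $t\notin J$. It is divergence free because $Y_i$ preserves volume. It has zero mean because, for divergence free $v$ with zero mean,
\[
\int_{\T}Y_*v\,dx=\int_{\T}v\,dx+\int_{\T}\nabla(Y-\mathrm{id})\,v\,dx=0 .
\]
For a time dependent field $v$ we have
\[
\partial_t(Y_{i*}v)=Y_{i*}\partial_tv+(Y_{i*}v)\cdot\nabla u-u\cdot\nabla(Y_{i*}v).
\]
The number of bundles and the functions $\tau_\alpha$ were fixed before $\eta_1$. Hence \eqref{eq:b1} gives
\begin{equation}\label{eq:w}
\|w(t)\|_{H^1}+\|\partial_tw(t)\|_{L^1}\le C_1\eta_1 .
\end{equation}

\section{The new interface: construction and estimates}

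Let $\chi'$ be the exact solution of
\[
\partial_t\chi'+u'\cdot\nabla\chi'=0,\qquad \chi'=\chi\quad\text{for }t\le\min J .
\]
Differentiating in time shows that the flow of $u'$ is
\[
X'(t)=
\begin{cases}
Y_i(t)\circ\psi^\alpha_{\tau_\alpha(t)}\circ X(t_i)&\text{on }X(t_i)^{-1}(U_\alpha),\\
X(t)&\text{elsewhere}.
\end{cases}
\]
In particular $X'=X$ once all the $\tau_\alpha$ have returned to zero. So $(u',\chi')$ is a subsolution that equals $(u,\chi)$ for $t\notin J$.

Let $t\in J$. The functions $\chi'(t)$ and $\chi(t)$ agree outside a compact subset of the union of the disjoint open sets $U_\alpha(t)=Y_i(t)(U_\alpha)$. Inside $U_\alpha(t)$ the old interface is $Y_i(t)(S^\alpha_0)$, and the new one is
\[
S_\alpha(t)=Y_i(t)\big(S^\alpha_{\tau_\alpha(t)}\big).
\]
By \eqref{eq:b1},
\begin{equation}\label{eq:old}
\|\chi'(t)-\chi(t)\|_{L^1}+\sum_\alpha\area\big(\Gamma(t)\cap U_\alpha(t)\big)\le C_1\eta_1 .
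\end{equation}

Consider a complete group $G$ with first index $i$, so that $|t-t_i|\le\beta$. By Lemma \ref{l:dist}, \eqref{eq:Y} and \eqref{eq:b2}, and then by Lemma \ref{l:strings}, \eqref{eq:Q} and \eqref{eq:osc},
\begin{align*}
\sum_{\alpha\in G}\area(S_\alpha(t))&=(1+O(\beta))\sum_{\alpha\in G}2\vartheta_\alpha l_\alpha+O(C_1\eta_1)\\
&=\frac{(\kappa g)(t)}M+O\Big(\frac\eps M+C_1\eta_1\Big).
\end{align*}
For a group in transit, the upper bound in \eqref{eq:b2} shows in the same way that its total area is at most $C/M+C_1\eta_1$. Absent groups are covered by \eqref{eq:old}. Since $1/M\le\eps$, we obtain
\begin{equation}\label{eq:incomplete}
\sum_{\alpha\text{ not in a complete group}}\area(S_\alpha(t))\le C\eps+C_1\eta_1 .
\end{equation}
Adding the $M-1$ complete groups and using \eqref{eq:old} once more, we conclude that
\begin{align}
|P(\chi')-P(\chi)-\kappa g|&\le C\eps+C_1\eta_1,\label{eq:per1}\\
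P(\chi'-\chi)&\le\kappa g+C\eps+C_1\eta_1 .\label{eq:per2}
\end{align}

\section{The new residual: construction and estimates}

Let $f'$ be the residual of $(u',\chi')$. Fix $t\in J$ and $\varphi\in\cD$. By \eqref{eq:res},
\[
\langle f'-f,\varphi\rangle=T_{\rm vel}+T_{\rm visc}+T_{\rm cap},
\]
where
\begin{align*}
T_{\rm vel}&=\int_{\T}\partial_tw\cdot\varphi-(u\otimes w+w\otimes u+w\otimes w):D\varphi\,dx,\\
T_{\rm visc}&=2\int_{\T}\big(\nu(\chi')Dw+(\nu(\chi')-\nu(\chi))Du\big):D\varphi\,dx,\\
T_{\rm cap}&=\langle\cC_{\chi'}-\cC_\chi,\varphi\rangle .
\end{align*}

\subsection{Velocity and viscous terms}

By \eqref{eq:korn}, \eqref{eq:w} and \eqref{eq:old},
\[
|T_{\rm vel}|+|T_{\rm visc}|\le C_1\eta_1 .
\]

\subsection{Capillary term}

By \eqref{eq:old} and \eqref{eq:incomplete},
\[
T_{\rm cap}=\sum_{G\text{ complete}}\ \sum_{\alpha\in G}\langle\cC_{S_\alpha(t)},\varphi\rangle+O(\eps+C_1\eta_1).
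\]
Fix a complete group $G$ with first index $i$. Let $\tilde\varphi$ be the pullback of $\varphi$ by $Y_i(t)$, as in Lemma \ref{l:dist}. Recall that $\sum_{\alpha\in G}\vartheta_\alpha l_\alpha\le C/M$, that $\|D\tilde\varphi\|_\infty\le2$, and that $\|\dv\tilde\varphi\|_\infty\le C\beta$. Then
\begin{align*}
\sum_{\alpha\in G}\langle\cC_{S_\alpha(t)},\varphi\rangle
&=\sum_{\alpha\in G}\langle\cC_{S^\alpha_1},\tilde\varphi\rangle+O\Big(\frac\beta M+C_1\eta_1\Big)\\
&=\sum_{\alpha\in G}\vartheta_\alpha\langle\Sigma_{s_\alpha},\tilde\varphi\rangle+O\Big(\frac\beta M+C_1\eta_1\Big)\\
&=\frac1M\int_{\T}Q_i:D\tilde\varphi\,dx+O\Big(\frac\eps M+C_1\eta_1\Big)\\
&=\frac1M\int_{\T}Q_i:D\varphi\,dx+O\Big(\frac\eps M+C_1\eta_1\Big)\\
&=-\frac1M\langle(\kappa f)(t),\varphi\rangle+O\Big(\frac{\eps^{1/2}}M+C_1\eta_1\Big).
\end{align*}
The first line uses Lemma \ref{l:dist}, the second uses \eqref{eq:b3}, and the third uses Lemma \ref{l:strings}. The fourth uses Lemma \ref{l:dist} together with $\beta\Lip Q_i\le C\eps$. The last uses \eqref{eq:Q} and \eqref{eq:osc}.

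There are $M-1$ complete groups, and $\|\kappa f\|_*/M\le C\eps$. Adding the three terms and taking the supremum over $\varphi\in\cD$, we arrive at
\begin{equation}\label{eq:newres}
\|f'-(1-\kappa)f\|_*\le C\eps^{1/2}+C_1\eta_1 .
\end{equation}

\section{Proof of the main proposition}

It remains to estimate the energy and to fix the parameters. By \eqref{eq:w} and \eqref{eq:old}, the kinetic energies of $u'$ and $u$ differ by at most $C_1\eta_1$. The two dissipation rates agree outside $J$ and differ by at most $C_1\eta_1$ on $J$. Together with \eqref{eq:per1}, this gives
\begin{equation}\label{eq:newgap}
|g'-(1-\kappa)g|\le C\eps+C_1\eta_1\qquad\text{on }(0,T).
\end{equation}

Let $c=\inf_{[\min J,T)}\mu$, which is positive because $e$ is admissible. Put $\eta'=\frac15\eta\min(1,c)$. Choose first $\eps$ and then $\eta_1$ so small that each error in \eqref{eq:w}, \eqref{eq:old}, \eqref{eq:per2}, \eqref{eq:newres} and \eqref{eq:newgap} is at most $\eta'$. Then \eqref{eq:p1}, \eqref{eq:p2} and \eqref{eq:p3} hold.

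For $t<\min J$ nothing has changed, so $\mu'=\mu$. For $t\ge\min J$,
\[
\mu'=g'-4\|f'\|_*\ge(1-\kappa)\mu-5\eta'\ge(1-\kappa-\eta)\mu .
\]
This is \eqref{eq:p4}, and Proposition \ref{p:main} is proved. \qed

\end{document}
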